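\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{Black hole entropy for the DT invariants of the Schoen threefold.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Donaldson--Thomas invariants of Schoen's Calabi--Yau threefold, in any fixed degree $k$ over the base, grow at exactly the rate given by the Bekenstein--Hawking formula. We deduce that the growth exponent of Denef and Moore, taken uniformly over curve classes, is strictly larger than $2$. The main step is to prove that the degree $k$ series is a meromorphic Siegel modular form for every $k$, which answers a question of Oberdieck and Pixton. The asymptotics then come from the circle method.
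\end{abstract}

\maketitle

\section{Introduction.}

Katz, Klemm and Vafa \cite{kkv} proposed that the curves on a Calabi--Yau threefold $X$ account for the entropy of a five dimensional black hole. If $\beta=J^2/2$ for a K\"ahler class $J$, the black hole of charge $\beta$ and spin $n/2$ \cite{bmpv} has entropy
\[ S(\beta,n)=2\pi\sqrt{(J^3/6)^2-n^2/4}. \]
This should be the leading term in the logarithm of the index
\[ \Omega(\beta,n)=\sum_g\binom{2g+2}{g+1+n}n_{g,\beta}, \]
where $n_{g,\beta}$ are the Gopakumar--Vafa invariants.

Under the scaling $(\lambda^2\beta,\lambda^3n)$ the entropy grows like $\lambda^3$. Denef and Moore \cite{dm} found that their derivation of the OSV formula extends to weak coupling only if cancellations reduce the growth of $\log|\DT_{\beta,n}|$ to $\lambda^2$. Here $\DT_{\beta,n}$ is the virtual count of ideal sheaves. Morrison \cite{mo} records this speculation, and notes that for $\beta=0$ it follows from Wright's theorem on plane partitions \cite{w}.

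For $\beta\neq0$ the evidence has been mostly numerical \cite{hkmt,akp}. There is an exact formula for the reduced invariants of $K3\times E$ \cite{dvv,op1}. As far as we know, it has not been shown for any simply connected $X$ that $\Omega(\beta,0)$, or the stable pair invariant with $n=0$, grows faster than exponentially in the degree.

We consider the Schoen threefold
\[ X=R_1\times_{\PP^1}R_2, \]
where $R_1,R_2$ are rational elliptic surfaces whose singular fibres lie over different points. It is a simply connected Calabi--Yau threefold of Euler characteristic zero. Let $F$ be the class of a fibre over $\PP^1$. A curve class $\beta$ is determined by its images $\alpha_i\in H_2(R_i)$, both of degree $k=\beta\cdot F$. If $\beta=J^2/2$, one computes $\alpha_1^2\alpha_2^2=4k(J^3/6)^2$, so that
\[ S(\beta,n)=\pi\sqrt{\alpha_1^2\alpha_2^2/k-n^2}. \]
Our first result is that this prediction is correct for each $k$.

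\begin{thm}\label{main}
Fix $k\geq1$ and $\kappa\geq1$. There is $\epsilon>0$ such that
\[ \log|\DT_{\beta,n}|=S(\beta,n)+O(1),\qquad \log|\Omega(\beta,n)|=S(\beta,n)+O(1) \]
as $\alpha_1^2\to+\infty$ with $\beta\cdot F=k$, $\kappa^{-1}\le\alpha_1^2/\alpha_2^2\le\kappa$ and $|n|\le\epsilon\alpha_1^2$.
\end{thm}

The exponential rate is of order $\sqrt k$, so no bound $e^{C\deg\beta}$ can hold. Letting $k$ grow with the degree gives more.

\begin{thm}\label{exponent}
Fix a polarization, and let $\mathsf M(\lambda)$ be the maximum of $|\DT_{\beta,n}|$ over $\deg\beta\le\lambda^2$ and $|n|\le\lambda^3$. Then
\[ \limsup_{\lambda\to\infty}\frac{\log\log\mathsf M(\lambda)}{\log\lambda}>2. \]
\end{thm}

Both results rest on Theorem \ref{siegel}, which says that the degree $k$ generating series is a meromorphic paramodular form of level $k$. Oberdieck and Pixton \cite[\S0.2]{op2} found this for $k=1$ and asked for the relation to Siegel modular forms when $k>1$. We do not determine the growth along a fixed ray $\lambda^2\beta$; see Section 4.

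\section{Setup.}

Write $e(x)=e^{2\pi ix}$. We have $H_2(R_i)=\langle\sigma,F\rangle\oplus E_8(-1)$, with $\sigma$ a section. Put $W=\sigma+F/2$ and let $\nu_i\in E_8$ be the component of $\alpha_i$. Set
\begin{gather*}
\mathsf q^\beta=e\big((W\cdot\alpha_1)T+(W\cdot\alpha_2)U+\nu_1\cdot\mathbf z_1+\nu_2\cdot\mathbf z_2\big),\\
\mathsf Z_k=e\Big(-\frac{T+U}2\Big)\sum_{\beta\cdot F=k}\sum_n(-1)^n\DT_{\beta,n}\,e(nz)\,\mathsf q^\beta .
\end{gather*}
As $\chi(X)=0$, the DT invariants equal the stable pair invariants \cite{br}. The GW/DT correspondence \cite{pa} and the Gopakumar--Vafa formula \cite{ip,diw} give
\begin{equation}\label{gv}
\sum_k\mathsf Z_kt^k=e\Big(-\frac{T+U}2\Big)\exp\sum_{\beta,g}\sum_{r\ge1}\frac{n_{g,\beta}}r(2\sin\pi rz)^{2g-2}\,\mathsf q^{r\beta}t^{r\beta\cdot F},
\end{equation}
with finitely many $g$ for each $\beta$. Each coefficient is a rational function of $e(z)$, expanded in $|e(z)|<1$.

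Fix $k\geq1$. For $\mu\in E_8/kE_8$ let $\theta_\mu(T,\mathbf z)=\sum_{\nu\equiv\mu}e(\nu^2T/2k+\nu\cdot\mathbf z)$. Half of the modularity is known. The following is \cite[Theorem 1, Corollary 1, \S0.2]{op2} after theta decomposition.

\begin{thm}[Oberdieck--Pixton]\label{op}
We have
\[ \mathsf Z_k=\sum_{\mu=(\mu_1,\mu_2)}\Psi_\mu\,\theta_{\mu_1}(T,\mathbf z_1)\theta_{\mu_2}(U,\mathbf z_2),\qquad \Psi_\mu=\sum c_\mu(D,H,n)\,e(DT+HU+nz). \]
Here $c_\mu(D,H,n)=(-1)^n\DT_{\beta,n}$ for $\nu_i\equiv\mu_i$, $D=(\alpha_1^2-k)/2k$ and $H=(\alpha_2^2-k)/2k$. It vanishes unless $D,H\geq-k-1$.

For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$, the vector $\Psi=(\Psi_\mu)$ satisfies
\begin{equation}\label{law}
\Psi\Big(T-\frac{kcz^2}{cU+d},\,gU,\,\frac z{cU+d}\Big)=(cU+d)^{-10}\rho(g)\Psi(T,U,z).
\end{equation}
This holds for each coefficient of $e(DT)$, as a formal Laurent series in $z$ with coefficients holomorphic in $U$. The representation $\rho$ acts on the index $\mu_2$ and is unitary, and all entries of $\rho\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ have modulus $k^{-4}$. The same holds with $(T,\mu_1)$ and $(U,\mu_2)$ exchanged.

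Finally, $\mathsf Z_0=\eta(T)^{-12}\eta(U)^{-12}$ and $\mathsf Z_1=\Theta_{E_8}(T,\mathbf z_1)\Theta_{E_8}(U,\mathbf z_2)/\chi_{10}$, where $\chi_{10}$ is the Igusa cusp form.
\end{thm}

For $x=(T,U,z)$ put $N(x)=TU-kz^2$. The matrix $\left(\begin{smallmatrix}U&z\\z&T/k\end{smallmatrix}\right)$ identifies
\[ \cH=\{x:\ \Im T>0,\ N(\Im x)>0\} \]
with the Siegel upper half space. By a result of Gritsenko (see \cite{aip}), the two families of substitutions \eqref{law} and the integer translations generate the paramodular group $K(k)$.

Let $\cD\subset\cH$ be the union of the Humbert surfaces
\[ aN(x)+bT+cU+jz+l=0,\qquad 0<\Delta:=j^2+4k(al-bc)\le\|j\|^2, \]
where $a,b,c,j,l\in\Z$ and $\|j\|\le k$ is the distance from $j$ to $2k\Z$. The generators preserve $\Delta$ and $\|j\|$, so $\cD$ is the preimage of an algebraic divisor in $K(k)\backslash\cH$.

If $a\neq0$, completing the square shows that on such a surface
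\begin{equation}\label{depth}
N(\Im x)\le\Delta/4ka^2 .
\end{equation}
If $a=0$, then $bc\geq0$ and $|j|\le k+\sqrt k\,|b+c|$. Hence $\cD$ does not meet the region
\begin{equation}\label{region}
0<\Im z<\min(\Im T,\Im U)/2k,\qquad N(\Im x)>k/4 .
\end{equation}

\begin{thm}\label{siegel}
The series $\Psi$ is the Fourier expansion in \eqref{region} of a meromorphic function on $\cH$ satisfying both laws \eqref{law}. Its poles lie on $\cD$, and their order is bounded by a polynomial in $k$. The span of the $\Psi_\mu$ is preserved by the weight $-10$ action of $K(k)$, and this action factors through a finite group.
\end{thm}

The input that is missing from Theorem \ref{op} is a Koecher principle.

\begin{prop}\label{koecher}
There is $M$, bounded by a polynomial in $k$, with the following property. If $\Phi$ is a holomorphic modular form for $K(k)$ vanishing to order $M$ along $\cD$, then the formal series $\Phi\Psi$ is supported in a translate of the cone $\{D,H\geq0,\ n^2\le4kDH\}$.
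\end{prop}

We prove this by wall-crossing in \S\S3.1--3.3. Convergence follows in \S3.4, and the asymptotics in \S\S3.5--3.6.

\section{Proof.}

\subsection{Stability conditions.}

By deformation invariance we may choose $X$. Let $Y=E_1\times E_2\times E_3$ be a product of pairwise non-isogenous elliptic curves, and let $\xi\in E_3$ have order two. Let $G\cong(\Z/2)^2$ be generated by the maps sending $(x_1,x_2,x_3)$ to $(-x_1,x_2,-x_3)$ and to $(x_1,-x_2,\xi-x_3)$.

For $i=1,2$ the minimal resolution $R_i$ of $(E_i\times E_3)/G$ is a rational elliptic surface over $E_3/G=\PP^1$ with two $I_0^*$ fibres. These four fibres lie over different points. The fibre product $X$ is the crepant resolution of $Y/G$. So $D^b(X)=D^b(\cX)$ for $\cX=[Y/G]$ \cite{bkr}. Let $\cN$ be the numerical Grothendieck group of this category.

Let $h_j$ be the pullback to $Y$ of the point class of $E_j$. Let $L$ be the lattice of classes $(r,c_1,c_2,m)=r+c_1h_1+c_2h_2+mh_1h_2$, with the quadratic form $2c_1c_2-2rm$ of signature $(2,2)$. The Chern character on $Y$ of a class $\gamma\in\cN$ is
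\[ P(\gamma)+Q(\gamma)h_3,\qquad P(\gamma),Q(\gamma)\in L. \]
Pushing forward from a general fibre gives $\iota:L\to\cN$, with $P(\iota\lambda)=0$, $Q(\iota\lambda)=4\lambda$ and $\chi(\gamma,\iota\lambda)=-P(\gamma)\cdot\lambda$. Tensoring by $\mathcal O(F)$ acts by $\mathsf t\gamma=\gamma+\iota P(\gamma)$.

For $\tau\in\HH^3$ put $\varpi=(1,\tau_1,\tau_2,\tau_1\tau_2)$ and
\[ Z(\gamma)=-\int_Ye^{-\sum\tau_jh_j}\operatorname{ch}\gamma=\varpi\cdot(Q-\tau_3P). \]
We use the following known results.

\smallskip
(S1) There is a continuous family of Bridgeland stability conditions $\sigma_\tau$ on $D^b(Y)$ with these central charges and with the support property. When $\Re\tau$ is rational and $\Im\tau$ is proportional to a rational vector, $\sigma_\tau$ is the double tilt of \cite{bmt}. The semistable objects of a given class and phase form an open substack of finite type in the stack of complexes \cite{bms,pit,opt}.

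\smallskip
(S2) Up to rescaling $Z$, the family is preserved by line bundles and by the Poincar\'e transform. The second statement holds at one point by \cite[Theorem 1.1]{pi}, hence everywhere by continuity. These functors generate the action of $\SL_2(\Z)$ on each $\tau_j$.

\smallskip
(S3) Each $\sigma_\tau$ induces a stability condition on $D^b(X)$, for which an object is semistable if and only if it is so on $Y$ \cite[\S10]{bms}. The moduli stacks are again of finite type. So there are generalized DT invariants $J_\tau(\gamma)$ obeying the wall-crossing formula of Joyce and Song \cite{js,pit}. The Behrend function identities for complexes are \cite[Theorem 2.6]{to}.

\smallskip
To state the formula, choose $\varsigma:\cN\to\C^*$ which is trivial on $\iota L$ and satisfies $\varsigma(\gamma+\gamma')=(-1)^{\chi(\gamma,\gamma')}\varsigma(\gamma)\varsigma(\gamma')$. Consider the Lie bracket $[\mathsf x^\gamma,\mathsf x^{\gamma'}]=\chi(\gamma,\gamma')\mathsf x^{\gamma+\gamma'}$. To each phase attach the element
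\[ \exp\sum\varsigma(\gamma)J_\tau(\gamma)\mathsf x^\gamma, \]
summed over the classes of that phase. The formula says that, to any finite order, this element is the phase-ordered product of the elements into which it breaks when $\tau$ is perturbed.

A \emph{splitting} of $\gamma$ is a decomposition into classes of semistable objects of one phase. There are finitely many. The formula expresses the jump of $J_\tau(\gamma)$ as a sum, over splittings $\gamma=\sum\gamma_i$ with at least two terms, of multiples of $\prod J_\tau(\gamma_i)$.

Let $Z^{(j)}$ be $Z$ with $\tau_j$ replaced by $\bar\tau_j$. The next inequality is a form of Y.~Liu's \cite{liu}. Our proof combines the isogeny trick of \cite{bms} with the monotonicity of phases under twisting, as used in \cite{li}.

\begin{lem}\label{bps}
A semistable object satisfies $|Z^{(j)}|\le|Z|$ for $j=1,2,3$.
\end{lem}

\begin{proof}
By the triangle inequality and the openness of stability, we may assume that $E$ is stable on $Y$ and that $\tau$ is rational. For small rational $\epsilon>0$, the object $E$ stays stable when $\tau_j$ is replaced by $\tau_j+\epsilon$. Let $\phi(\epsilon)$ be its phase.

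Let $f$ be multiplication by $m$ on $E_j$, where $m^2\epsilon$ is an integer $\geq2$. Let $\mathcal L$ be a line bundle of that degree on $E_j$. The double tilt commutes with $f^*$ \cite[\S6]{bms}. So $f^*E$ and $f^*E\otimes\mathcal L^{-1}$ are semistable for the same stability condition, with phases $\phi(0)$ and $\phi(\epsilon)$. A general section of $\mathcal L$ gives a nonzero map from the second to the first. Hence $\phi(\epsilon)\le\phi(0)$, and $\Im(\partial_{\tau_j}Z/Z)\le0$. As $Z$ is affine in $\tau_j$, this says $\Re(Z^{(j)}/Z)\le1$.

Applying (S2), we get
\[ \Re\Big(\frac{c\tau_j+d}{c\bar\tau_j+d}\cdot\frac{Z^{(j)}}Z\Big)\le1 \]
for all coprime $c,d$. The first factor takes a dense set of values in the unit circle.
\end{proof}

\begin{lem}\label{fibre}
If $P(\gamma)=0$ then $J_\tau(\gamma)=0$.
\end{lem}

\begin{proof}
Suppose a semistable class has $\varpi\cdot P=0$, that is, $Z^{(3)}=Z$. By Lemma \ref{bps} the same holds for every term of a splitting, so all their central charges are independent of $\tau_3$. Thus a stable factor $E$ of an object of class $\gamma$ is stable for all $\tau_3$. It follows that $E(-F)$ is stable of the same phase. A fibre meeting the support of $E$ gives a map $E(-F)\to E$ which is not an isomorphism, and is therefore zero. So $E$ is supported on one fibre.

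The invariant $J_\tau(\gamma)$ is the Euler integral of a canonical constructible function, obtained from a logarithm in the Hall algebra. Objects on different fibres are orthogonal, so this function is supported on objects lying over a single point of $\PP^1$.

Near any point of $\PP^1$, the stack $\cX$ is a product with $E_j$ for $j=1$ or $2$. The group $E_j\times\operatorname{Pic}^0(E_j)$ acts on the objects over that point. It preserves stability and the Behrend function, and hence our function. Now twist by a line bundle on $E_{3-j}$, push forward to $E_j$ and take the determinant. Since $Q(\gamma)\neq0$, we can choose the line bundle so that the rank and degree of the pushforward are not both zero. This gives an equivariant map to a component of $\operatorname{Pic}(E_j)$, on which the group acts transitively. The integral is therefore a multiple of $\chi(E_j)=0$.
\end{proof}

Call a splitting \emph{essential} if at least two of its terms have $P\neq0$. By Lemma \ref{fibre}, $J_\tau(\gamma)$ is locally constant wherever $\gamma$ has no essential splitting.

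\subsection{Chambers.}

Stable pairs of degree $k$ have $P(\gamma)=P_0:=(1,0,0,-k)$. Identify $x=(T,U,z)$ with $(z,-T,-U,kz)\in P_0^\perp\otimes\C$, and let $\mathcal C\subset P_0^\perp\otimes\mathbb R$ be the cone of imaginary parts of points of $\cH$.

A \emph{wall} is a set $\mathcal C\cap P'^\perp$ with $P'\in L$, $P'^2\geq0$ and $0<P_0\cdot P'<2k$. The projections of such $P'$ to $P_0^\perp$ have square bounded below, so the walls are locally finite.

There is a unique multiple $y+iv$ of $\varpi$ with $y,v$ orthonormal, $y\cdot P_0=0$ and $v\cdot P_0>0$. Looking at $\tau_1=\tau_2=i\sqrt k$ shows that $y\in\mathcal C$. Every such pair with $y\in\mathcal C$ arises from one point $(\tau_1,\tau_2)$. Write $\tau_3=s+it$, and for a class $\gamma$ put
\[ p=v\cdot P,\qquad d=y\cdot(Q-sP). \]
The rescaled central charge is $d+tp+i\big(v\cdot(Q-sP)-t\,y\cdot P\big)$. Call $\gamma$ \emph{active} if it has semistable objects and this number is real and positive.

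Write $\lambda^-$ for the projection of $\lambda$ to the negative definite plane $\langle y,v\rangle^\perp$. This plane is spanned by the real and imaginary parts of $\varpi'=(1,\bar\tau_1,\tau_2,\bar\tau_1\tau_2)$. For an active class, Lemma \ref{bps} gives
\begin{equation}\label{ineq}
t(y\cdot P)^2\le pd,\qquad p,d\geq0,\qquad |(Q-sP)^-|^2+t^2|P^-|^2\le(d+tp)^2 .
\end{equation}
The first inequality is the case $j=3$. The second follows from it since $d+tp>0$. The third is the sum of the cases $j=1,2$. In particular $P^2\geq p^2-(p+d/t)^2$. As $p$ and $d$ are additive and $P^2$ is an integer, we obtain the following.

\begin{lem}\label{limit}
Let $(y,v)$ range over a compact set, and let $\gamma$ be active with $p,d\le B$. For $t$ large in terms of $B$, every term of a splitting of $\gamma$ has $P$ in a fixed finite set, $P^2\geq0$ and $|y\cdot P|\le Bt^{-1/2}$. \qed
\end{lem}

Suppose $P(\gamma)=P_0$ and $y$ is on no wall, and take $s=v\cdot Q/v\cdot P_0$. By Lemma \ref{limit}, for large $t$ the vectors $P$ in a splitting of $\gamma$ lie in one half of the closed light cone of $y^\perp$. If two of them were nonzero, $y$ would be on a wall. This argument is locally uniform in $(y,v)$. So
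\[ J_y(\gamma):=J_\tau(\gamma),\qquad t\gg0, \]
is well defined and depends only on the chamber containing $y$. It is invariant under $\mathsf t$, and by \eqref{ineq}
\begin{equation}\label{support}
J_y(\gamma)\neq0\ \Longrightarrow\ y\cdot Q(\gamma)\geq0 .
\end{equation}

\begin{lem}\label{pt}
There is a chamber in which $J_y(\gamma)=\DT_{\beta,n}$ for all classes $\gamma$ with Chern character $(1,0,-\beta,-n)$ on $X$ and $\beta\cdot F=k$.
\end{lem}

\begin{proof}
Consider the points $\tau$ for which, for some $\varrho\geq\varrho_0$,
\[ \varrho\le|\tau_j|\le2\varrho,\quad |\arg\tau_j-\tfrac{2\pi}3|\le\tfrac1{10}\quad(j=1,2),\qquad |\tau_3|\geq m\varrho,\quad \tfrac\pi4\le\arg\tau_3\le\tfrac{3\pi}4 . \]
We claim that $\gamma$ has no essential splitting in this connected region, if $\varrho_0$ is large in terms of $k$ and $m$ is large in terms of $\gamma$.

Since $Q(\gamma)$ has rank zero, $|Z|\asymp t\varrho^2$ and $|Z^{(j)}/Z|\geq1-\delta_j$. Here $\delta_j=O_k(\varrho^{-2})$ for all $j$, and $\delta_3=O_\gamma(m^{-1}\varrho^{-2})$. Take a splitting with $Z(\gamma_i)=u_iZ(\gamma)$, so $\sum u_i=1$. Lemma \ref{bps} and the near equality in the triangle inequality give
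\[ Z^{(j)}(\gamma_i-u_i\gamma)=O\big(|Z|\sqrt{u_i\delta_j}\big). \]
Now $Z^{(3)}-Z=2it\,\varpi\cdot P$ and $\overline{Z^{(2)}}-Z^{(1)}=2it\,\varpi'\cdot P$. So the pairings of $P(\gamma_i)-u_iP_0$ with $\varpi$ and $\varpi'$ are $O_k(\varrho\sqrt{u_i})$. Therefore $P(\gamma_i)$ has rank $u_i+O_k(\sqrt{u_i}/\varrho)$, and its two middle entries are $O_k(\sqrt{u_i})$.

It follows that exactly one term has rank one. The others have rank zero, so $u_i=O_k(\varrho^{-2})$ and $P(\gamma_i)=(0,0,0,m_i)$. The bound on $\delta_3$ then gives
\[ -m_i=u_i(k-\tau_1\tau_2)+O_\gamma(m^{-1/2}). \]
The argument of $k-\tau_1\tau_2$ is close to $\pi/3$. Taking imaginary parts shows that the right side is $O_\gamma(m^{-1/2})$. So $m_i=0$, which proves the claim.

Fix $(\tau_1,\tau_2)$ in this range with $y$ on no wall. By the claim we may compute $J_y(\gamma)$ at a point with $\tau_1=\tau_2$, $\tau_3=m\tau_1$ and $\Im Z(\gamma)=0$, where $m$ is an integer and $\Re\tau_1$ is rational and very negative. Such points lie on a hyperbola with asymptote $\arg\tau_1=2\pi/3$.

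By the definition of the double tilt, the semistable objects there are the extensions $I\to E\to\mathcal T[-1]$, with $\mathcal T$ zero dimensional and $I$ tilt semistable of tilt slope zero. Beyond the largest wall for tilt stability, these $I$ are exactly the torsion free sheaves of rank one with the given $\operatorname{ch}_{\le2}$ \cite{bmt,bms}.

The line bundle $I^{**}$ is numerically trivial on $Y$. The characters by which the stabilizers act on it are determined by the parities of the Euler pairings of $\gamma$ with point sheaves of $\cX$, so they are trivial. Since $X$ is simply connected, $I^{**}=\mathcal O_\cX$. By Serre duality the map $I\to\mathcal O_\cX$ extends uniquely to $E$, and its cone is a sheaf of dimension at most one. This sheaf is pure exactly when $E$ has no subobject $\mathcal T'[-1]$ with $\mathcal T'$ zero dimensional. So every $E$ is uniquely an extension of a stable pair by such an object. By Lemma \ref{fibre}, $J_y(\gamma)$ is the stable pair invariant of $\cX$.

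Finally, fix $\beta$ modulo the curves contracted in $Y/G$. By \cite{bcr}, the stable pair series of $\cX$ and the quotient $\DT(X)_\beta/\DT_{\rm exc}(X)$ are expansions of the same rational function. The formula for $\mathsf Z_0$ gives $\DT_{\rm exc}(X)=1$. Since $D$ and $H$ are bounded below, $\DT(X)_\beta$ involves only finitely many curve classes. So the denominator of this function involves only $e(z)$. Both series expand it in $|e(z)|<1$, and they agree.
\end{proof}

Fix a stable pair class $\gamma_0$ with residue $\mu$, and put
\[ \Psi^y=\sum_{\lambda\in L/\Z P_0}\varsigma(\gamma_0+\iota\lambda)\,J_y(\gamma_0+\iota\lambda)\,e(x\cdot\lambda). \]
The representative $\lambda=-(0,d_2,d_1,n)$ adds $d_1E_1+d_2E_2$ to the curve class and $n$ to the Euler characteristic. It multiplies $\varsigma$ by $(-1)^n$, and $x\cdot\lambda=d_1T+d_2U+nz$. So in the chamber of Lemma \ref{pt}, $\Psi^y$ is $\Psi_\mu$ times a monomial.

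\subsection{Crossing a wall.}

We now show that crossing a wall re-expands a rational function. This mechanism appears in \cite{bcr}, and for $1/\chi_{10}$ in \cite{cv}.

Let $y_0$ lie on exactly one wall $P'^\perp$. Let $\Lambda$ be the saturation of $\langle P_0,P'\rangle$ in $L$, and let $0\neq w\in\Lambda\cap P_0^\perp$. Choose $\epsilon>0$ so that the segment joining $y_\pm=y_0\pm\epsilon w$ lies in $\mathcal C$ and meets no other wall.

Let $\cS$ be the set of nonzero $P\in\Lambda$ such that both $P$ and $P_0-P$ lie in the cone $\{\lambda^2\geq0,\ \lambda\cdot P_0\geq0\}$. For $P\in\cS\setminus\{P_0\}$, the surfaces $x\cdot P\in\Z$ have $a=0$ and
\[ j\equiv P_0\cdot P \pmod{2k},\qquad \Delta=(P_0\cdot P)^2-2kP^2 . \]
Replacing $P$ by $P_0-P$ gives the same $\Delta$, so $\Delta\le\|j\|^2$ and these surfaces lie in $\cD$. At most two elements of $\cS$ share the same $P_0\cdot P$ and $\Delta$, so $|\cS|$ is bounded by a polynomial in $k$.

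\begin{lem}\label{wall}
We have $R\,\Psi^{y_+}=R\,\Psi^{y_-}$, where $R=\prod_{P\in\cS\setminus\{P_0\}}(1-e(x\cdot P))^{6k}$.
\end{lem}

\begin{proof}
Take $v=P_0/\sqrt{2k}$, keep $s$ bounded, and write $ty=ry_0+uw$ with $|u|\le\epsilon r$. For a class with $P\in\Lambda$, the rescaled central charge is real when
\[ v\cdot(Q-sP)=u\,w\cdot P . \]
This equation does not involve $r$. So Lemma \ref{limit} has the following consequence.

\smallskip
$(*)$ Let $\gamma$ be active with $P(\gamma)\in\cS$. As long as $d(\gamma)\le B$ and $r$ is large in terms of $B$, every term of a splitting has $P\in\cS\cup\{0\}$. Hence varying $r$ changes neither the activity nor the invariant of $\gamma$ or of these terms.

\smallskip
\emph{Step 1: a limiting diagram.} Fix $B$, and consider the active classes with $P\in\cS$ and $y_0\cdot Q\le B$, for $u$ in a bounded interval. By \eqref{ineq} we have $Q=O(d+r)$. So $d\le O(B)+O(|u|(d+r)/r)$, which bounds $d$ when $r$ is large. By $(*)$, these classes and their invariants are independent of large $r$. Fixing one such $r$ shows that there are finitely many. Letting $r\to\infty$ shows that they, and all terms of their splittings, have $y_0\cdot Q\geq0$.

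Let $\mathfrak g$ be the nilpotent Lie algebra spanned by the $\mathsf x^\gamma$ with $P\in\cS$ and $0\le y_0\cdot Q\le B$, all other monomials being set to zero. Each class is active on part of a line in the $(s,u)$ plane. To a generic path, attach the ordered product in $\exp\mathfrak g$ of the elements for the lines it crosses, with exponents $\pm1$ given by the direction of crossing. By (S3) and Lemma \ref{fibre}, this product depends only on the endpoints.

Let $\mathsf B_u$ be the product along the segment from $(s_0,u)$ to $(s_0+4,u)$, for generic $s_0$ and $u$. The twist $\mathsf t$ translates the diagram by $4$. So for any $u,u'$,
\begin{equation}\label{conj}
\mathsf B_{u'}=\mathsf t(V)\,\mathsf B_uV^{-1}\qquad\text{for some }V\in\exp\mathfrak g .
\end{equation}

\emph{Step 2: an invariant of \eqref{conj}.} On the graded piece $\mathfrak g_P$, the twist $\mathsf t$ is multiplication by $\mathsf x^{\iota P}$. Invert the elements $1-\mathsf x^{\iota P}$ for $P\in\cS\setminus\{P_0\}$. The bracket extends, because it is a Poisson bracket.

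Given $\mathsf B\in\exp\mathfrak g$, we can now solve for $V$, by induction on $P_0\cdot P$, so that $\log(\mathsf t(V)\mathsf BV^{-1})$ has degree $P_0$. The solution is unique up to a central factor of degree $P_0$. Therefore
\[ \mathcal R(\mathsf B):=\log(\mathsf t(V)\mathsf BV^{-1})\bmod(1-\mathsf x^{\iota P_0}) \]
is well defined, and $\mathcal R(\mathsf B_u)$ is independent of $u$.

Explicitly, $\mathcal R(\mathsf B)$ is the degree $P_0$ part of $\log\mathsf B$, plus nested brackets of at most $2k$ components of other degrees. Each such term involves at most $6k$ divisions and differentiations. So $R$ is a denominator for $\mathcal R(\mathsf B)$, under the identification $\mathsf x^{\iota\lambda}=e(x\cdot\lambda)$.

\emph{Step 3: the limit $u\to+\infty$.} Fix $B'>0$. Suppose a class of the diagram is active at height $u$ and has $w\cdot Q\le B'$. Then $d$ is bounded above for all $r\geq u/\epsilon$, uniformly in $u$. For large $u$, statement $(*)$ lets us decrease $r$ to $u/\epsilon$, where $y$ is proportional to $y_+$.

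If $P\neq P_0$, then $y_+\cdot P\neq0$, and this contradicts the first inequality in \eqref{ineq} for large $u$. If $P=P_0$, it shows that for large $u$ the invariant of a given class $\gamma$ in the diagram is $J_{y_+}(\gamma)$.

Expand $\mathcal R(\mathsf B_u)$ in the direction of increasing $w\cdot Q$. For large $u$ all the bracket terms have $w\cdot Q>B'$. As $B'$ is arbitrary, the coefficient of each $\mathsf x^\gamma$ in this expansion is $\varsigma(\gamma)J_{y_+}(\gamma)$. Letting $u\to-\infty$ shows in the same way that the opposite expansion has coefficients $\varsigma(\gamma)J_{y_-}(\gamma)$. As $B$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{koecher}]
Let $M$ bound $6k|\cS|$ for all walls. The form $\Phi$ is supported in the dual cone $\mathcal C^\vee=\{D,H\geq0,\ n^2\le4kDH\}$. So the products $\Phi\Psi^y$ are defined, by \eqref{support}.

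At a wall, each line parallel to $\Lambda/\Z P_0$ meets the support of $\Phi$ in a finite set. The vanishing of $\Phi$ makes each of the resulting Laurent polynomials divisible by $R$. Thus $\Phi=R\Phi'$, with $\Phi'$ supported in a translate of $\mathcal C^\vee$.

By Lemma \ref{wall}, the series $\Phi\Psi^y$ is the same for all chambers. It therefore satisfies the support condition \eqref{support} for a dense set of $y\in\mathcal C$, so it is supported in a translate of $\mathcal C^\vee$. Now apply Lemma \ref{pt}.
\end{proof}

\subsection{Convergence.}

Automatic convergence of symmetric formal series of holomorphic Jacobi forms is known \cite{brr,aip}. Our hypotheses are weaker, so we give a direct argument.

Let $\Xi=\Phi\Psi$ be as in Proposition \ref{koecher}, with Fourier coefficients $a(D,H,n)$. Let $\varphi_D(U,z)$ be the coefficient of $e(DT)$. As a power series in $z$, it satisfies the modular law of a vector-valued Jacobi form of index $m=kD$. Its weight is independent of $D$.

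\begin{lem}\label{jacobi}
Each $\varphi_D$ converges on $\HH\times\C$ to a weakly holomorphic Jacobi form.
\end{lem}

\begin{proof}
Write $\varphi_D=\sum f_\nu(U)z^\nu$ and fix $r\geq1$. Put $a_\nu=r^\nu\sup_{\Im U=1/2}|f_\nu|$ and $s_\nu=a_0+\dots+a_\nu$. Constants may depend on $D$ and $r$.

Up to translation, finitely many modular substitutions carry the line $\Im U=1/4$ into the strip $1/2\le\Im U\le4$. They rescale $z$ by a factor of at most $4$. The $f_\nu$ have poles of bounded order at the cusp. So the maximum principle and the modular law give $r^\nu|f_\nu|\le C4^\nu s_\nu$ on that line. Hence the Fourier modes with $H>2\nu$ contribute at most $C4^\nu e^{-\pi\nu}s_\nu$ to $a_\nu$.

For $H\le2\nu$, the support condition gives $|n|\le C\sqrt\nu$. Lagrange interpolation recovers $a(D,H,n)$ from the first $O(\sqrt\nu)$ Taylor coefficients. For large $\nu$ this gives
\[ |a(D,H,n)|\,e^{-\pi H}\le\nu^{C\sqrt\nu}s_\nu . \]
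These modes therefore contribute at most $\nu^{C\sqrt\nu}(C\sqrt\nu)^\nu s_\nu/\nu!$ to $a_\nu$.

Altogether $a_\nu\le C2^{-\nu}s_\nu$, so $s_\nu$ is bounded. As $r$ is arbitrary, the series converges for $\Im U\geq1/2$ and all $z$. By the modular law it converges everywhere. It is periodic in $z$, and together with the modular law this gives the elliptic law.
\end{proof}

\begin{lem}\label{converge}
The series $\Xi$ converges on $\cH$.
\end{lem}

\begin{proof}
Constants are now independent of $D$. Let $D>0$. Using the elliptic law to arrange $|n|\le m$, the support condition gives $H-n^2/4m\geq-C$ on the support of $\varphi_D$. For real $\alpha,\beta$ put
\[ f_{\alpha,\beta}(U)=e(m\alpha^2U)\,\varphi_D(U,\alpha U+\beta)=\sum a(D,H,n)\,e\big((H+n\alpha+m\alpha^2)U+n\beta\big). \]
All frequencies here are at least $-C$. The norms $|f_{\alpha,\beta}|$ are periodic in $(\alpha,\beta)$. Up to the automorphy factor, $\SL_2(\Z)$ permutes them by its linear action on $(\alpha,\beta)$.

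Let $b_D$ be the maximum of these norms on $\Im U=1/2$. The maximum principle and reduction to the fundamental domain give $|f_{\alpha,\beta}|\le b_De^{C/\Im U}$ for $\Im U\le1/2$. Taking $\alpha=-n/2m$ and integrating over $\beta$ and $\Re U$, we get
\begin{equation}\label{hecke}
|a(D,H,n)|\le b_D\,e^{C\sqrt{H+C}} .
\end{equation}

Every $\SL_2(\Z)$-orbit in $\mathbb R^2/\Z^2$ contains points with $\alpha$ arbitrarily close to $0$. Fix $\epsilon>0$. By compactness, a finite set of matrices suffices to move any point into $|\alpha|<\epsilon$. So $|f_{\alpha,\beta}(U)|\geq b_D/C$ at some point with $|\alpha|<\epsilon$ and $C^{-1}\le\Im U\le C$.

If $\epsilon$ is small in terms of $k$, and $D$ is large, the terms with $H>D/2$ have frequency at least $H/2$. By \eqref{hecke} their sum is $o(b_D)$. Hence
\[ b_D\le CD^2\max_{H\le D/2,\ n}|a(D,H,n)| . \]

Bound the right side by \eqref{hecke} with $T$ and $U$ exchanged. The finitely many $H\le0$ do no harm, since Jacobi forms of negative index vanish and those of index zero are modular forms. Let $b(x)$ be the maximum of $1$ and of the numbers $b_D$ with $D\le x$, for both expansions. We have shown $b(x)\le e^{C\sqrt x}\,b(x/2)$, so $\log b(x)=O(\sqrt x)$. Thus the coefficients of $\Xi$ grow subexponentially. With the support condition, this gives convergence.
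\end{proof}

\begin{proof}[Proof of Theorem \ref{siegel}]
The quotient $\Xi/\Phi$ is meromorphic, satisfies both laws \eqref{law}, and is independent of $\Phi$. By the theorem of Baily and Borel, modular forms of large weight are sections of a very ample bundle. So varying $\Phi$ confines the poles to $\cD$, with order $O(M)$.

Fix a small $\Im z>0$. For small nonzero $e(T)$ and $e(U)$ the quotient is holomorphic, and it is meromorphic at the origin. So it is a Laurent series in these variables. This series equals $\Psi$, because both become $\Xi$ on multiplication by $\Phi$.

The span of the components is preserved by generators of $K(k)$. The kernel of this action contains nontrivial translations. By Margulis' normal subgroup theorem it has finite index.
\end{proof}

\subsection{The circle method.}

As for $1/\chi_{10}$ \cite{dvv}, one pole will dominate. First we compute it.

The formula for $\mathsf Z_0$ shows that $n_{0,\beta}=0$ when $\beta\cdot F=0$. So in \eqref{gv}, the only terms of degree at most $k$ with a pole at $z=-1/k$ are the $k$-fold covers of genus zero classes of degree one. By the formula for $\mathsf Z_1$, the series of these $n_{0,\beta}$ is $\pm\Theta_{E_8}\Theta_{E_8}\mathsf Z_0$. Also $\Theta_{E_8}(kT,k\mathbf z)=\theta_0(T,\mathbf z)$. Hence the polar part of $\Psi_\mu$ along $z=-1/k$ is
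\[ \pm\frac{\delta_{\mu,0}\,g(T)g(U)}{4\pi^2k\,(kz+1)^2},\qquad g(T)=\big(\eta(T)\eta(kT)\big)^{-12}. \]

The composite of the two inversions in \eqref{law} is $x\mapsto(-U,-T,z)/N$, with automorphy factor $N=N(x)$. So for \emph{every} $\mu$, the polar part of $\Psi_\mu$ along the surface $N+kz=0$ is
\begin{equation}\label{polar}
C_\mu\,\frac{N^{12}\,g(-U/N)\,g(-T/N)}{(N+kz)^2},\qquad |C_\mu|=\frac1{4\pi^2k^9}.
\end{equation}
The numerator has no zeros on $\cH$.

Up to integer translation, this is the only surface in $\cD$ with $|a|=1$ and $\Delta=k^2$. By \eqref{depth}, on all other surfaces with $a\neq0$ we have
\begin{equation}\label{gap}
N(\Im x)\le\max\big((k-1)^2/4k,\ k/16\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
After enlarging $\kappa$ we may assume $\kappa^{-1}\le D/H\le\kappa$. Put
\[ S_0=2\pi\sqrt{kDH},\quad t_0=\tfrac12\sqrt{kH/D},\quad u_0=\tfrac12\sqrt{kD/H},\quad \delta=\frac1{10k\kappa},\quad \vartheta=\delta^3, \]
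and assume $|n|\le\vartheta S_0$. The coefficient $c_\mu(D,H,n)$ is the integral of $\Psi_\mu\,e(-DT-HU-nz)$ over a real torus in the region \eqref{region}. We take $\Im U$ large and
\[ T=t_0(i+\xi_1),\qquad z=\tfrac12+\xi_2+i\vartheta,\qquad |t_0\xi_1|,\ |\xi_2|\le\tfrac12 . \]
By \eqref{gap}, the only poles with $\Im U\geq(1-\delta)u_0$ are translates of $U_*=kz(z-1)/T$. We have
\[ \frac{\Im U_*}{u_0}=\frac{1-4(\xi_2-\vartheta\xi_1)^2}{1+\xi_1^2}+4\vartheta^2 . \]

Let the \emph{major arc} be the set $\xi_1^2+4\xi_2^2\le\delta/2$, and the \emph{minor arc} its complement. Over the minor arc we lower $\Im U$ to $(1-\delta/4)u_0$ and cross no pole. Over the major arc we lower it to $(1-\delta)u_0$ and cross only $U_*$. Let $\mathfrak B$ be the maximum of $|\Psi|$ on the new contours. Their contribution is at most
\begin{equation}\label{minor}
\mathfrak B\,e^{(1-\delta/8)S_0+2\pi|n|\vartheta}\le\mathfrak B\,e^{(1-\delta/9)S_0}.
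\end{equation}
The contours stay in a compact set disjoint from $\cD$, so $\mathfrak B$ is bounded in terms of $k$ and $\kappa$.

Write \eqref{polar} as $\mathcal A/(U-U_*)^2$, and put $\omega=T/it_0$ and $\zeta=z-\frac12$. Up to sign, the residue contributes
\[ 2\pi i\iint\big(\partial_U\mathcal A-2\pi iH\mathcal A\big)\big|_{U=U_*}\,e^{\phi}\,dT\,dz,\qquad \phi=\frac{S_0}2\Big(\omega+\frac{1-4\zeta^2}\omega\Big)-2\pi in\zeta, \]
integrated over the major arc. Put $S=\sqrt{S_0^2-\pi^2n^2}$. The phase $\phi$ has a critical point at $\omega=S_0/S$, $\zeta=-\pi in/2S$, with critical value $S$.

Translate the major arc by $O(\vartheta)$ so that it passes through this point. Along the boundary, $\Re\phi\le(1-\delta/9)S_0$ during the translation. On the translated arc, $\Re\phi$ has a unique and nondegenerate maximum at the critical point. By Laplace's method the modulus of the integral is asymptotic to
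\begin{equation}\label{major}
C\,\frac{Ht_0}{S_0}\,|\mathcal A|\,e^S ,
\end{equation}
with $\mathcal A$ evaluated at the critical point and $C\asymp1$. The factor multiplying $e^S$ is bounded above and below, and \eqref{minor} is exponentially smaller. Since $S=S(\beta,n)+O(1)$, this proves the statement for $\DT_{\beta,n}$.

Next, $(-1)^n\Omega(\beta,n)$ is the coefficient of $e(nz)\mathsf q^\beta$ in $(2\sin\pi z)^4\mathsf G_k$, where
\[ \mathsf G_k=\sum_{\beta\cdot F=k}\sum_gn_{g,\beta}(2\sin\pi z)^{2g-2}\mathsf q^\beta . \]
By \eqref{gv}, $\mathsf G_k-\mathsf Z_k/\mathsf Z_0$ is a polynomial in the series $\mathsf Z_j/\mathsf Z_0$ with $j<k$, with all variables multiplied by positive integers. On the region swept out by our contours $N(\Im x)>(k-1)/4$, so these series are holomorphic there by Theorem \ref{siegel}. The same computation therefore applies. The function $\mathcal A$ is multiplied by $(2\sin\pi z)^4/\mathsf Z_0$, which is nonzero at the critical point.
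\end{proof}

\subsection{Dependence on $k$.}

\begin{proof}[Proof of Theorem \ref{exponent}]
We may assume that the upper limit is finite. Then $\log|\DT_{\beta,n}|$ is bounded by a polynomial in $\deg\beta$ and $|n|$. Let $k$ be a large prime. We write $A$ for constants independent of $k$, which may change from line to line.

Take $D=H$, $n=0$ and $\kappa=1$ in the previous proof. The contours are then at distance at least $k^{-A}$ from $\cD$. On a $k^{-A}$-neighbourhood of the major arc we have $|\log\mathcal A|\le k^A$. So \eqref{major} holds up to a factor $2$ once $H\geq k^A$. We claim that
\begin{equation}\label{bound}
\log\mathfrak B\le k^A .
\end{equation}

Granting this, \eqref{minor} is negligible for $H\geq k^A$. Take $\alpha_1=\alpha_2=k\sigma+hF$, with $h=k^{A_0}$ for a large integer $A_0$. Then $\deg\beta=O(h)$, while
\[ \log|\DT_{\beta,0}|\geq\sqrt k\,h=h^{1+1/2A_0}. \]
So the upper limit is at least $2+1/A_0$.

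It remains to prove \eqref{bound}. We use matrix coordinates on $\cH$, with imaginary part $\mathbf Y$. The surfaces in $\cD$ are Humbert surfaces for $\Sp_4(\Z)$ of invariant at most $k^2$. The Humbert surface of invariant $\Delta$ lies in the zero set of a level one form whose weight is polynomially bounded in $\Delta$ \cite{vdg}. So there is a level one form $\Phi_1\neq0$ of weight at most $k^A$ such that $\Xi_1=\Phi_1\Psi$ is holomorphic. Scale $\Phi_1$ so that its maximum modulus on the torus $\mathbf Y=I/4$ is $1$.

Since $\rho$ is unitary, the Petersson norm of $\Xi_1$ is invariant under the principal congruence subgroup $\Gamma(k)\subset K(k)$. Let $b$ be its maximum on the $\Sp_4(\Z)$-orbit of the torus. Siegel's fundamental domain lies in $\mathbf Y\geq I/4$. So Koecher's principle, the maximum principle and reduction give
\begin{equation}\label{hecke2}
|\Xi_1|\le b\,v^{-k^A},\qquad|\Phi_1|\le v^{-k^A}\qquad\text{for }\mathbf Y\geq vI,\ 0<v\le\tfrac14 .
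\end{equation}
In particular a Fourier coefficient of $\Xi_1$ of trace $m$ is at most $b(m+4)^{k^A}$. The same holds for $\Phi_1$ with $b=1$.

By the Bruhat decomposition, the cosets of $\Gamma(k)$ have representatives with entries at most $k^A$. So $b$ is attained at a point with $\mathbf Y\geq k^{-A}I$. At that point the Fourier modes of trace larger than a suitable power of $k$ contribute at most $b/2$. The remaining coefficients are sums of at most $k^A$ products of a coefficient of $\Phi_1$ with an invariant $\DT_{\beta,n}$, where $\deg\beta,|n|\le k^A$. By our assumption, $\log b\le k^A$.

On the domain $\mathbf Y>k^{-2}I$, which is again a Siegel half space, the function $\log|\Phi_1|-k^A$ is negative and plurisubharmonic. At one point of the torus it equals $-k^A$. Our contours lie in an invariant ball about this point of radius $O(\log k)$, and so of volume at most $k^A$. By the mean value inequality, the integral of $\big|\log|\Phi_1|\big|$ over this ball is at most $k^A$.

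Finally, apply the mean value inequality to $\log|\Psi|=\log|\Xi_1|-\log|\Phi_1|$ on a ball of radius $k^{-A}$ about a point of a contour. With \eqref{hecke2} this gives \eqref{bound}.
\end{proof}

\section{Final Remarks.}

\paragraph{\textbf{Rays}.} The prediction of \cite{kkv} concerns a fixed ray $\lambda^2\beta$, where $k$ is comparable to $D$ and $H$. We have not reached this range, and we have not shown that the exponent in Theorem \ref{exponent} is $3$. The main term \eqref{polar} is explicit for every $k$. What is missing is a sharp bound, uniform in $k$, for the contribution of the other poles.

\medskip
\paragraph{\textbf{Divergence}.} Theorem \ref{main} shows that $\sum_\beta\Omega(\beta,0)e^{-J\cdot\beta}$ diverges for every K\"ahler class $J$, and the same holds for $\DT_{\beta,0}$. So the sum over $k$ must be treated as a formal series, although each $\mathsf Z_k$ converges.

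\medskip
\paragraph{\textbf{MacMahon's function}.} When $\chi(X)\neq0$, free points can spoil the exponent $2$ for a reason unrelated to black holes. Let $X$ be the crepant resolution of $E^3/\Z_3$, which has $\chi=72$, and let $\ell$ be a line in an exceptional plane. In class $d\ell$ the DT series is that of local $\PP^2$ multiplied by $M(-q)^{69}$, where $M$ is MacMahon's function. In the variable $-q$, the local series has coefficients of one sign \cite{mnop} and begins in degree $-d(d-3)/2$. So $|\DT_{d\ell,0}|$ is at least the number of plane partitions of $d(d-3)/2$, and Wright's theorem gives an exponent of at least $8/3$. This effect is absent for the Schoen threefold, where DT and stable pair invariants agree.

\medskip
\paragraph{\textbf{Other poles}.} For $k\geq5$ the divisor $\cD$ contains Hilbert modular surfaces. For example, a decomposition $P_0=P'+P''$ with $P'^2=P''^2=2$ gives $\Delta=k^2-4k$. Poles along these surfaces would not appear as poles of any Fourier--Jacobi coefficient. Lemma \ref{wall} suggests that they do occur, with residues built from series of lower degree, but we have not proved this.

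\end{document}
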